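\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz}
\usepackage[colorlinks=true,linkcolor=blue!50!black,citecolor=blue!50!black]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sk}{\mathbb S}
\newcommand{\Lad}{\mathsf L}
\newcommand{\Cell}{\mathsf C}
\newcommand{\Blk}{\mathsf B}
\newcommand{\gibbs}[1]{\langle #1\rangle}
\newcommand{\ind}{\mathbf 1}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}

\title{A reentrant ferromagnetic boundary in the\\ Gaussian Ising spin glass on the square lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
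\maketitle

\begin{abstract}
We prove that the nearest-neighbour Ising spin glass on $\Z^2$ with independent Gaussian
couplings is reentrant. Let $\mu_*$ be the mean coupling at the multicritical (Nishimori) point,
and fix any positive temperature other than the multicritical one. If the mean coupling exceeds
$\mu_*$ by a small enough amount, then every Gibbs state at that temperature has zero
magnetization, although the same couplings are ferromagnetically ordered at their Nishimori
temperature. The ferromagnetic region therefore touches the vertical line through the
multicritical point at no other positive temperature. The result rests on a strict form of
Nishimori's gauge inequality, which bounds correlations off the Nishimori line by correlations on
that line at a strictly smaller bias. To prove it, we write the reciprocal of the partition
function as a positive Gaussian integral, and deduce that certain \emph{signed} distributions of
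couplings have nonnegative averaged Gibbs weights. The proof uses no computer assistance. It
needs a continuous component in the coupling law and does not cover $\pm J$ couplings.
\end{abstract}

\section{Introduction}\label{sec:intro}

\subsection{The question}

Put independent Gaussian couplings $J_e$ of mean $\mu>0$ and variance one on the
nearest-neighbour edges of $\Z^2$. This is the Edwards--Anderson model with bias $\mu$. Write
$\E_\mu$ for the disorder average and $\sigma_A=\prod_{x\in A}\sigma_x$. On a finite subgraph $G$,
let $\gibbs{\cdot}_{G,\beta}$ be the Gibbs measure with weight $\exp(\beta\sum_eJ_e\sigma_e)$. For
finite $\Lambda\subset\Z^2$, let $\gibbs{\cdot}^\zeta_{\Lambda,\beta}$ be the Gibbs measure with the
spins outside $\Lambda$ fixed to $\zeta$. Let $M_L$ be the average spin in
$\Lambda_L=\{-L,\dots,L\}^2$.

On the Nishimori line $\beta=\mu$, the spontaneous magnetization
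\[
m(\mu)=\lim_{L\to\infty}\E_\mu\gibbs{\sigma_0}^+_{\Lambda_L,\mu}
\]
exists and is nondecreasing (Section~\ref{sec:planted}). It vanishes for small $\mu$ by Newman's
percolation criterion~\cite{Newman}, and it is positive for large $\mu$ by the Peierls bound of
Horiguchi and Morita~\cite{HM}; both criteria are stated in~\cite[\S9]{Pei}. Thus
\[
\mu_*=\inf\{\mu:m(\mu)>0\}\in(0,\infty),
\]
and $(\mu,\beta)=(\mu_*,\mu_*)$ is the multicritical point. Numerically,
$\mu_*\approx1.021$~\cite{PHP}. Nishimori's gauge inequality~\cite{N81},
\begin{equation}\label{eq:gauge}
\bigl(\E_\mu\gibbs{\sigma_A}_{G,\beta}\bigr)^2\le\E_\mu\gibbs{\sigma_A}_{G,\mu},
\end{equation}
and its version with plus boundary conditions rule out ferromagnetism at every temperature when
$\mu<\mu_*$.

What happens just to the right of the line $\mu=\mu_*$? Nishimori~\cite{N86} and
Kitatani~\cite{Kitatani} argued, for $\pm J$ couplings, that the phase boundary follows the
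corresponding vertical line below the multicritical point. Numerical work indicates instead that
it bends back slightly, both for $\pm J$ couplings~\cite{Nobre,WHP,TK} and for Gaussian
ones~\cite{PHP,TK}. In that case an ordered sample can lose its order when it is cooled, which is
called reentrance. Pei~\cite{Pei} recently proved that both behaviours occur in related models,
and left the nearest-neighbour square lattice as the first of his open problems. We decide the
question of verticality on that lattice for Gaussian couplings.

\subsection{Main results}

\begin{theorem}[Reentrance on $\Z^2$]\label{thm:main}
Let $\mathcal B$ be a compact subset of $(0,\infty)\setminus\{\mu_*\}$. There is $\delta>0$ such
that the following hold.
\begin{enumerate}
\item[\textup{(a)}] \emph{Order at the Nishimori temperature.} If $\mu>\mu_*$ and $\beta=\mu$, then
almost surely there is a Gibbs state in which $\gibbs{M_L}\to m(\mu)>0$.
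\item[\textup{(b)}] \emph{No order at the temperatures of $\mathcal B$.} If $|\mu-\mu_*|\le\delta$
and $\beta\in\mathcal B$, then for each $\eps>0$ there is $c>0$ such that
\[
\E_\mu\max_\zeta\,\gibbs{\ind\{|M_L|>\eps\}}^\zeta_{\Lambda_L,\beta}\le e^{-cL^2}
\qquad\text{for all large }L.
\]
The same bound holds with free or periodic boundary conditions. For almost every $J$, every
infinite-volume Gibbs state gives probability one to $\{M_L\to0\}$.
\end{enumerate}
\end{theorem}

Part (a) is standard, and the new statement is (b). Take any $\beta>\mu_*$ and then $\mu$ slightly
larger than $\mu_*$. Cooling from temperature $1/\mu$ to temperature $1/\beta$ destroys the
ferromagnetic order. Geometrically, the closure of the ferromagnetic region in $(0,\infty)^2$ meets
the line $\mu=\mu_*$ only at the multicritical point.

The reason is that \eqref{eq:gauge} can be strictly improved whenever $\beta\ne\mu$. Let $\Cell$ be
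the subgraph induced on $\{x:|x_1|+|x_2|\le100\}$, with boundary
$\partial\Cell=\{x:|x_1|+|x_2|=100\}$. Its translates by $\Z(100,100)+\Z(100,-100)$ are called
\emph{cells}. They partition the edges of $\Z^2$. The union $\Sk$ of their boundaries is the
\emph{skeleton}.

\begin{theorem}[Strict gauge inequality]\label{thm:strict}
Let $\mu_0>0$, and let $\mathcal B$ be a compact subset of $(0,\infty)\setminus\{\mu_0\}$. There is
$\delta\in(0,\mu_0)$ such that, whenever $|\mu-\mu_0|\le\delta$ and $\beta\in\mathcal B$,
\[
\bigl(\E_\mu\gibbs{\sigma_A}_{G,\beta}\bigr)^2\le\E_{\mu_0-\delta}\gibbs{\sigma_A}_{G,\mu_0-\delta}
\]
for every finite union of cells $G$ and every set $A$ of skeleton vertices of $G$.
\end{theorem}

\paragraph{Scope.} The constant $\delta$ is not explicit, and we do not show that it is uniform as
$\beta\to\infty$. Theorem~\ref{thm:main}(b) excludes ferromagnetism, but it does not exclude
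spin-glass order or prove that the Gibbs state is unique. Pei states his problem for $\pm J$
couplings and in terms of uniqueness, and in that form it remains open. Our theorems do extend to
other coupling laws with a continuous component near zero (Section~\ref{sec:discussion}).

\subsection{Relation to earlier work}

\paragraph{Reentrance.} The closest work is~\cite{Pei}. It proves that the boundary is vertical in
the Sherrington--Kirkpatrick model and reentrant in the fully connected $p$-spin models, $p\ge3$.
It also proves reentrance, with uniqueness of the Gibbs state at low temperature, on a planar
lattice in which each bond of $\Z^2$ is replaced by a gadget of $20032$ edges. That proof decimates
the gadgets and then applies a Peierls bound and a percolation bound. As explained there, neither
bound applies near the multicritical point of $\Z^2$ itself. Earlier, Carlson, Chayes, Chayes,
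Sethna and Thouless~\cite{CCCST} found a reentrant bifurcation in the recursion on the Bethe
lattice. Inference at a mismatched temperature has recently been studied by replica field theory
in~\cite{SWJY}. We know of no earlier proof of reentrance at positive temperature for the Gaussian
model on any lattice $\Z^d$.

\paragraph{Borrowed tools.} The Bayesian reading of the Nishimori line is classical~\cite{Iba}. We
compare observations in the less-noisy order, in its $\chi^2$ form~\cite{MP}. Such comparisons were
applied to spin synchronization by Polyanskiy and Wu~\cite{PW} and by Abbe and
Boix-Adser\`a~\cite{AB}. That a local loss can move a critical point strictly is the principle of
Aizenman and Grimmett~\cite{AG}. The determinant in Section~\ref{sec:network} comes from the
dimer representation of the squared Ising model~\cite{Dub,BdT,CDC}, and it is a real form of the
network models of~\cite{CF,GRL}. Writing an inverse determinant as a bosonic integral is familiar
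from the supersymmetric treatment of this model~\cite{GRL} and from lattice gauge
theory~\cite{WP}. Our plaquette moves amount to changing one value of Smirnov's discrete primitive
$H$~\cite{Smirnov}. Undoing noise with a signed kernel is also used in quantum error
mitigation~\cite{TBG}. The main new ingredient is Theorem~\ref{thm:signed}.

\subsection{How the proofs go}

\paragraph{The obstruction.} After a random gauge transformation, the couplings are noisy
observations of a hidden configuration $\tau$, and a Gibbs sample is an estimate of $\tau$.
Inequality~\eqref{eq:gauge} says that no estimate beats the posterior mean. To improve it, we want
to produce the Gibbs sample from strictly noisier observations. But a Gibbs measure at positive
temperature determines its couplings, so any added noise changes it. An approximate simulation
does not suffice either. A small error per site leaves room for a small magnetization, and the
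frustrated model has no monotonicity with which to absorb the error.

\paragraph{The idea.} We add noise and then remove it exactly, using a \emph{signed} kernel. This
is legitimate as long as the resulting average of Gibbs measures is nonnegative. Planarity gives a
way to check this. The square of the partition function $Z$ is a determinant, so $1/Z=Z/Z^2$ is a
sum over spins and an integral over a real field, with positive local weights. In this formula the
couplings of a small region enter only through a bounded factor and through one vector: the image
of an incoming wave under the scattering matrix of the region. A signed density is therefore
harmless if, for each incoming wave, its positive part sufficiently outweighs its negative part
on each level set of the outgoing wave.

We use a region of $66$ edges, the \emph{ladder}. If $\beta\ne\mu$, these level sets cross the
level sets of the posterior correlation $\Gamma$ between the two ends of the ladder, uniformly in
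the incoming wave. This yields a harmless signed density under which $\Gamma$ has
\emph{negative} variance. A negative variance is what is needed to undo a loss of information.
Placing ladders suitably in a cell, we obtain observations that are strictly less informative
than the couplings but still produce the Gibbs sample on the skeleton exactly.

\subsection{Organization}

Section~\ref{sec:prelim} recalls the planted model and the determinant formula.
Section~\ref{sec:signed} constructs the signed density, and Section~\ref{sec:channel} uses it to
build the noisier observations. Section~\ref{sec:proofs} deduces the two theorems.
Section~\ref{sec:discussion} treats other coupling laws and lists open problems.

\section{The planted model and the scattering network}\label{sec:prelim}

For real couplings $K=(K_e)$ on a finite graph, put
$\pi_K(\sigma)=Z(K)^{-1}\exp\sum_eK_e\sigma_e$.

\subsection{The planted model}\label{sec:planted}

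Let $(\tau_x)$ be independent uniform signs, independent of $J$, and put $\tilde J_e=\tau_eJ_e$.
Given $\tau$, the $\tilde J_e$ are independent with laws $N(\mu\tau_e,1)$. If $\sigma$ is drawn
from $\pi_{\beta\tilde J}$, then $(\sigma_x\tau_x)_x$ is a sample from $\pi_{\beta J}$. By Bayes'
formula, the conditional law of $\tau$ given $\tilde J$ on a finite graph is $\pi_{\mu\tilde J}$.
Hence
\[
\gibbs{\sigma_A}_{G,\mu}=\tau_A\,\E[\tau_A\mid\tilde J_{E(G)}],\qquad
\gibbs{\sigma_A}^+_{\Lambda,\mu}=\tau_A\,\E[\tau_A\mid\tilde J,\tau_{\Lambda^c}],
\]
and taking expectations gives
\begin{equation}\label{eq:square}
\E_\mu\gibbs{\sigma_A}_{G,\mu}=\E\bigl[\E[\tau_A\mid\tilde J_{E(G)}]^2\bigr],\qquad
\E_\mu\gibbs{\sigma_A}^+_{\Lambda,\mu}=\E\bigl[\E[\tau_A\mid\tilde J,\tau_{\Lambda^c}]^2\bigr].
\end{equation}
The second quantity is nonincreasing in $\Lambda$. It is nondecreasing in $\mu$, because adding
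independent Gaussian noise to $\tilde J$ and rescaling lowers $\mu$. By backward martingale
convergence, the plus measures converge almost surely to a Gibbs state, and the limit is the same
for any two exhausting sequences of boxes. This state is therefore translation covariant, and the
ergodic theorem gives $\gibbs{M_L}\to m(\mu)$. This proves Theorem~\ref{thm:main}(a).

\subsection{The scattering network}\label{sec:network}

Let $G=(V,E)$ be a box in $\Z^2$. Its medial graph has a \emph{node} for each edge of $G$, and a
\emph{link} for each corner between two edges that are consecutive around a vertex. Orient the
links counterclockwise around the vertices of $G$. Incoming and outgoing links then alternate
around each node. The faces of the medial graph, called \emph{plaquettes}, are directed cycles. A
\emph{vertex plaquette} surrounds a vertex of $G$, and a \emph{face plaquette} lies in a face of
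$G$. Away from the boundary the medial graph is a square lattice, on which the two types form a
checkerboard.

Define $\theta_e$ by $\sin\theta_e=\tanh2K_e$ and $\cos\theta_e=1/\cosh2K_e$. Let $U=U(K)$ be the
following matrix indexed by links. If $c$ enters the node $e$ and $c'$ leaves it, then
$U_{c'c}=\pm\cos\theta_e$ when the turn from $c$ to $c'$ follows a vertex plaquette, and
$U_{c'c}=\pm\sin\theta_e$ when it follows a face plaquette. All other entries are zero.

\begin{proposition}[Known]\label{prop:det}
The signs can be chosen, independently of $K$, so that the $2\times2$ block of $U$ at every node
is orthogonal and
\[
Z(K)^2=2^{|V|}\prod_{e\in E}\cosh(2K_e)\;\bigl|\det(I-U(K))\bigr|\qquad(K\in\R^E).
\]
\end{proposition}

For positive couplings this is the genus-zero case of~\cite[Theorem~19]{BdT}; see
also~\cite[Theorem~2.1]{dT}. It is stated there with the determinant replaced by a dimer partition
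function. The dimers live on the bipartite graph obtained by opening each node into a
quadrilateral with side weights $\cos\theta_e,\sin\theta_e,\cos\theta_e,\sin\theta_e$, the links
having weight one. Kasteleyn's theorem~\cite{Kasteleyn} expresses this partition function as a
determinant, up to a fixed sign. Index both colour classes by the links, and change the signs of
rows so that the diagonal is positive. The matrix is then $I-U$, and Kasteleyn's sign condition on
a quadrilateral says that its block is orthogonal. The identity extends to all real $K$ by
analyticity.

\section{A signed density with nonnegative Gibbs averages}\label{sec:signed}

\subsection{The ladder and the result}

Take the staircase $(0,0),(1,0),(1,1),(2,1),\dots,(11,11)$, with ends $v_-=(0,0)$ and
$v_+=(11,11)$. Its $22$ edges are consecutive nodes in a row of the medial lattice. Adding the
nodes directly above and below them gives a $22\times3$ rectangle of nodes $(j,-1),(j,0),(j,1)$,
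$1\le j\le22$. The corresponding $66$ edges of $\Z^2$ form the \emph{ladder} $\Lad$
(Figure~\ref{fig:ladder}). A \emph{copy} of $\Lad$ is its image under an isometry of $\Z^2$.

\begin{figure}[t]
\centering
\begin{tikzpicture}[scale=0.8]
\foreach \i in {0,1,2}{
 \draw[ultra thick] (\i,\i)--(\i+1,\i)--(\i+1,\i+1);
 \draw (\i,\i)--(\i,\i+1)--(\i+1,\i+1);
 \draw (\i+1,\i-1)--(\i+1,\i)--(\i+2,\i);}
\fill (0,0) circle (3pt) node[left]{$v_-$};
\fill (3,3) circle (3pt) node[right]{$v_+$};
\foreach \y in {-0.6,1,2.6}{\draw (6.8,\y)--(13.2,\y);}
\foreach \x in {8,10,12}{
 \draw (\x,-1.1)--(\x,3.1);
 \foreach \y in {-0.6,1,2.6}{\fill (\x,\y) circle (3pt);}}
\node at (9,1.8) {$P_j$};
\node[above] at (9,2.6) {\small$g_j$};
\node[below] at (9,1) {\small$h_j$};
\node[left] at (8,1.8) {\small$u_j$};
\node[right] at (10,1.8) {\small$u_{j+1}$};
\node[left] at (8,0.2) {\small$\bar u_j$};
\node[right] at (10,0.2) {\small$\bar u_{j+1}$};
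\end{tikzpicture}
\caption{Left: a ladder in $\Z^2$, drawn with $6$ columns in place of $22$. The thick staircase is
the middle row. Right: three columns in the medial lattice, with the notation of
Lemma~\ref{lem:trans}.}
\label{fig:ladder}
\end{figure}

Fix $\lambda>0$ with $\lambda\ne1$; later $\lambda$ will be $\mu/\beta$. For $K\in\R^\Lad$, let
$\Gamma(K)$ be the expectation of $\sigma_{v_-}\sigma_{v_+}$ under $\pi_{\lambda K}$ on the graph
$\Lad$ alone.

\begin{theorem}[Signed density]\label{thm:signed}
There are a number $\Gamma_*$ and bounded, compactly supported functions $q_+,q_-\ge0$ on
$\R^\Lad$ such that $q=q_+-q_-$ has the following properties.
\begin{enumerate}
\item[\textup{(i)}] $\int q\,\dd K=1$, $|\Gamma_*|\le\frac12$, and $|\Gamma|\le\frac12$ on the
supports of $q_\pm$.
\item[\textup{(ii)}] $9\int(\Gamma-\Gamma_*)^2q_+\,\dd K<\int(\Gamma-\Gamma_*)^2q_-\,\dd K$.
\item[\textup{(iii)}] Let $\Lad_1,\dots,\Lad_n$ be vertex-disjoint copies of $\Lad$ in a finite
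subgraph of $\Z^2$. For all values of the couplings outside these copies, and every $\sigma$,
\[
\int\pi_K(\sigma)\prod_{i=1}^nq(K_{\Lad_i})\,\dd K_{\Lad_i}\ge0 .
\]
\end{enumerate}
\end{theorem}

\subsection{Waves and plaquette moves}

In the rest of this section the couplings on the ladder are positive, and we use the coordinates
\[
t_e=\log\sinh2K_e=\log\tan\theta_e .
\]
We allow any signs that make the blocks of $U$ orthogonal, and both orientations of the links,
since a reflection reverses the orientation. There are finitely many such choices, and constants
are uniform over them.

A link is \emph{internal} if both of its ends are nodes of $\Lad$, and \emph{external} if exactly
one is. A \emph{wave} is a real function $\phi$ on these links such that, at each node of $\Lad$,
the block of $U$ maps the two incoming values to the two outgoing values. Its \emph{input} and
\emph{output} are its values on the incoming and outgoing external links. No entry of a block
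vanishes, so any two of the four values at a node determine the other two.

A wave with zero input has zero output, because each block preserves sums of squares. It then
vanishes at a corner node of the rectangle, and so, node by node, everywhere. Hence $I-U_\Lad$ is
invertible, where $U_\Lad$ is the restriction of $U$ to internal links, and every input $\psi$
belongs to exactly one wave. We write its output as $T(K)\psi$.

Call a wave \emph{generic} if it vanishes on no internal link. We may also build a wave node by
node from arbitrary values on the left and bottom sides of the rectangle. If the only nonzero
value is at the left end of one row, the wave is nonzero on all links of that row and on all
links directly above it. So each internal value is a nonzero linear function of $\psi$. By
Fubini's theorem, for almost every $\psi$ the wave is generic for almost every $K$.

Let $P$ be one of the $42$ plaquettes of the rectangle, and let $e$ be a node of $P$. Let
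$a_{P,e}$ be the entry of $U$ that joins the two links of $P$ at $e$. Let $\phi_{P,e}$ be the
product of the values of $\phi$ on the \emph{other} two links of $P$. Put
\[
V_P=\sum_{e\in P}\frac{\phi_{P,e}}{a_{P,e}}\,\frac{\partial}{\partial t_e},\qquad
N_P=\Bigl(\sum_{\{c,c'\}}\phi(c)^2\phi(c')^2\Bigr)^{1/2},
\]
where the second sum is over the six pairs of links of $P$. For a fixed input, $\phi$ is a smooth
function of $t$, and $V_P$ is a smooth vector field.

\begin{lemma}[Plaquette moves]\label{lem:move}
Fix the input $\psi$.
\begin{enumerate}
\item[\textup{(a)}] The output $T(K)\psi$ is constant along the flow of $V_P$.
\item[\textup{(b)}] Put $X_P=V_P/N_P$ where $N_P>0$. On each bounded set of $t$, the quantities
$|X_P|$, $|X_P\log N_P|$, $|\operatorname{div}X_P|$, $|X_P\Gamma|$ and $|X_PX_P\Gamma|$ are bounded
independently of $\psi$.
\end{enumerate}
\end{lemma}

\begin{proof}
We claim that $V_P\phi(c)=0$ for $c\notin P$, and that
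\begin{equation}\label{eq:move}
V_P\phi(c)=\mp\prod_{c'\in P,\ c'\ne c}\phi(c')\qquad(c\in P),
\end{equation}
with the upper sign for a vertex plaquette. Since the input determines the wave, it suffices to
check the differentiated relations at a node $e$ of $P$. Let $x,y$ be the incoming and outgoing
values on $P$ at $e$, and let $x',y'$ be the other incoming and outgoing values. After changing
the sign of $y'$ if necessary,
\[
y=ax+bx',\qquad y'=-bx+ax',\qquad a=a_{P,e},\quad a^2+b^2=1 .
\]
Let $P$ be a vertex plaquette and put $p=\phi_{P,e}$. Then $\partial_{t_e}a=-ab^2$ and
$\partial_{t_e}b=a^2b$, so along $V_P$ we have $\dot a=-b^2p$ and $\dot b=abp$. The claimed values
$\dot x=-py$ and $\dot x'=0$ give
\[
\dot y=-p(ay-by')=-px,\qquad \dot y'=bp\,(y-ax-bx')=0,
\]
as required. For a face plaquette all these derivatives change sign. This proves the claim and
(a).

By~\eqref{eq:move}, $|V_P(\phi(c)\phi(c'))|\le2N_P^2$ for distinct links $c,c'$ of $P$, since each
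of its two terms is a product of two pair products. Also $|V_P|\le CN_P$. These bounds give
everything in (b) except the divergence. For that, write
$\operatorname{div}X_P=N_P^{-1}\operatorname{div}V_P-X_P\log N_P$. On internal links,
$\partial_{t_e}\phi=(I-U_\Lad)^{-1}(\partial_{t_e}U)\phi$. This is bounded by $C(|x|+|y|)$, because
$x$ and $y$ determine all four values at $e$. Hence $|\partial_{t_e}\phi_{P,e}|\le CN_P$, and so
$|\operatorname{div}V_P|\le CN_P$.
\end{proof}

\subsection{Some plaquette move changes the correlation}

The next lemma is the only place where $\lambda\ne1$ is used.

\begin{lemma}[Transversality]\label{lem:trans}
There are an open ball $\mathcal U$ in the coordinates $t$ and a constant $c_0>0$ such that
$0<\Gamma<\frac12$ on $\mathcal U$ and the following holds. For every $t\in\mathcal U$ and every
generic wave, some plaquette $P$ satisfies $|V_P\Gamma|\ge c_0N_P$.
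\end{lemma}

\begin{proof}
\emph{Choice of couplings.} Fix $0<k\le1/(2\lambda)$. Give the middle node $(j,0)$ the coupling
$k_j$, where $k_j=k$ for odd $j$ and $k_j=2k$ for even $j$, and let $\theta_j$ be its angle. Give
the outer nodes $(j,\pm1)$ the couplings with $\sin\theta=\eps z^j$. The number $z>0$ depends only
on $\lambda$ and $k$ and is specified in Step~3. Call this point $t^\eps$.

Let $\eps\to0$ and $|t-t^\eps|\le\eps$. Then $\Gamma\to\prod_j\tanh(\lambda k_j)\in(0,\frac12)$. At
an outer node, $\partial_{t_e}\log\Gamma=O(\eps)$, since $\dd K_e/\dd t_e=O(\eps)$. At the node
$(j,0)$,
\[
\partial_{t_e}\log\Gamma\to\gamma_j:=\frac{\lambda\tanh2k_j}{\sinh2\lambda k_j}>0 .
\]
The two values of $\gamma_j/\cos\theta_j=\lambda\sinh(2k_j)/\sinh(2\lambda k_j)$ have ratio
$\cosh(2k)/\cosh(2\lambda k)$. Since $\lambda\ne1$,
\begin{equation}\label{eq:mismatch}
\frac{\gamma_j}{\cos\theta_j}\ne\frac{\gamma_{j+1}}{\cos\theta_{j+1}}\qquad\text{for all }j .
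\end{equation}
Suppose that the lemma is false. Then along a sequence $\eps\to0$ there are points $t$ with
$|t-t^\eps|\le\eps$, and generic waves, such that $|V_P\Gamma|\le\eps N_P$ for all $P$. We may take
the signs and the orientation to be fixed along the sequence.

\emph{Step 1: the relation at each plaquette.} Let $h_j$ be the value on the link between $(j,0)$
and $(j+1,0)$, and let $u_j$ be the value on the link between $(j,0)$ and $(j,1)$. For
$1\le j\le21$, let $P_j$ be the plaquette above $h_j$. Let $g_j$ be the value on its top link if
$P_j$ is a vertex plaquette, and $\eps$ times that value if it is a face plaquette. Put
$\alpha_j=a_{P_j,(j,0)}$ and $\alpha'_j=a_{P_j,(j+1,0)}$; these have nonzero limits. Bars denote
the same objects in the lower half of the ladder. The orthogonal relations at the middle nodes
give
\begin{equation}\label{eq:node}
h_j=\alpha_ju_j+\bar\alpha_j\bar u_j=\alpha'_ju_{j+1}+\bar\alpha'_j\bar u_{j+1},\qquad
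\rho_j^2:=u_j^2+\bar u_j^2=h_{j-1}^2+h_j^2>0 .
\end{equation}
Define
\[
\ell_j=\gamma_j\alpha'_ju_{j+1}+\gamma_{j+1}\alpha_ju_j,
\]
and let $n_j$ be the sum of the absolute values of the six pair products of
$g_j,h_j,u_j,u_{j+1}$.

For a vertex plaquette, $V_{P_j}\log\Gamma=g_j\ell_j/(\alpha_j\alpha'_j)+o(n_j)$ and
$N_{P_j}\le n_j$. For a face plaquette the same two statements hold for $\eps V_{P_j}$ and
$\eps N_{P_j}$, because $|a_{P_j,e}|$ has order $\eps$ at the outer nodes. In both cases
\begin{equation}\label{eq:small}
g_j\ell_j=o(n_j).
\end{equation}
Pass to a subsequence along which the ratio of each of $g_i,\bar g_i,h_i,u_i,\bar u_i,\rho_i$ to
each $\rho_j$ converges in $[-\infty,\infty]$. Say that $j$ is \emph{blocked above} if
$g_j=o(\min(\rho_j,\rho_{j+1}))$, and define \emph{blocked below} with $\bar g_j$. If $j$ is not
blocked above, then $|h_j|$ and $\min(|u_j|,|u_{j+1}|)$ are $O(|g_j|)$. Thus
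$n_j\le C|g_j|\max(\rho_j,\rho_{j+1})$, and \eqref{eq:small} gives
\begin{equation}\label{eq:unblocked}
\ell_j=o\bigl(\max(\rho_j,\rho_{j+1})\bigr).
\end{equation}

\emph{Step 2: runs.} A \emph{run} is a maximal interval of columns on which the ratios
$\rho_i/\rho_j$ have finite nonzero limits. Suppose that $\rho_{j+1}/\rho_j\to\infty$. Then $h_j$,
$u_j$ and $\bar u_j$ are $o(\rho_{j+1})$, so by~\eqref{eq:node} both $u_{j+1}$ and $\bar u_{j+1}$
have order $\rho_{j+1}$. Hence \eqref{eq:unblocked} and its lower version both fail. The case
$\rho_{j+1}/\rho_j\to0$ is symmetric. So an index $j$ that separates two runs is blocked both
above and below.

Fix a run $I$. Divide the wave by $\rho_i$ for one $i\in I$ and pass to the limit, keeping the
same letters. Then $0<\rho_j<\infty$ on $I$, and $\ell_j=0$ whenever $j,j+1\in I$ and $j$ is not
blocked above.

\emph{Step 3: if $j<j'$ are blocked above and $\{j+1,\dots,j'\}\subset I$, then $u_i=0$ for
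$j<i\le j'$.} We may assume that no index between $j$ and $j'$ is blocked above. Then $\ell_i=0$
for $j<i<j'$. So either all these $u_i$ vanish, or none does and the ratios $|u_i/u_{j+1}|$ are
fixed numbers independent of $z$. Assume the latter.

Of the two plaquettes $P_{i-1},P_i$, let $P_{\nu(i)}$ be the vertex plaquette and $P_{f(i)}$ the
face plaquette. The relation at the node $(i,1)$ tends to
\[
u_i=\pm g_{\nu(i)}\pm z^ig_{f(i)}\qquad(j<i\le j').
\]
Here $g_j=g_{j'}=0$, and the intermediate $g_i$ have finite limits by induction on $i$. Multiply
the $i$th relation by $z^{-\nu(i)/2}$. Each intermediate $g_i$ now appears in two consecutive
relations with coefficients of equal modulus. This modulus is $z^{-i/2}$ if $P_i$ is a vertex
plaquette, and $z^{(i+1)/2}$ otherwise. Adding the relations with suitable signs gives
\[
\sum_{j<i\le j'}\pm z^{-\nu(i)/2}\,\frac{u_i}{u_{j+1}}=0 .
\]
Each power of $z$ in this sum comes either from a single $u_i$, or from a pair $u_\nu,u_{\nu+1}$
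where $P_\nu$ is a vertex plaquette and $\ell_\nu=0$. In the second case
\[
\gamma_\nu\cos\theta_{\nu+1}\,|u_{\nu+1}|=\gamma_{\nu+1}\cos\theta_\nu\,|u_\nu|,
\]
so $|u_\nu|\ne|u_{\nu+1}|$ by~\eqref{eq:mismatch}. Thus $z^{-1/2}$ is a root of a nonzero
polynomial. As $j$, $j'$, the signs and the half of the ladder vary, only finitely many
polynomials arise, and they depend only on $\lambda$ and $k$. We choose $z$ at the outset to avoid
their roots. This proves the claim and its lower version.

\emph{Step 4: conclusion.} If a run contained neither column $1$ nor column $22$, Steps~2 and~3
would give $u_i=\bar u_i=0$ on it, contrary to $\rho_i>0$. So there are at most two runs, and one
of them, $I$, has at least $11$ columns. Consider ten consecutive indices $j$ with $j,j+1\in I$. By
Step~3, $\ell_j=0$ at each of them, except possibly the first and the last that are blocked above.
The same holds for $\bar\ell_j$. With at most four exceptions among ten, there are two adjacent
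indices at which $\ell_j=\bar\ell_j=0$. By~\eqref{eq:node},
\[
\ell_j+\bar\ell_j=(\gamma_j+\gamma_{j+1})\,h_j .
\]
So two adjacent values $h_{j-1},h_j$ vanish, and $\rho_j=0$ for some $j\in I$. This is a
contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:signed}}

Let $\Gamma_*$ be the value of $\Gamma$ at the centre of $\mathcal U$, and put
$\Sigma_s=\{t\in\mathcal U:|\Gamma-\Gamma_*|<s\}$.

\begin{lemma}[Transport to a thin slab]\label{lem:slab}
There are a ball $\mathcal U_0\subset\mathcal U$ and a constant $C_1$ such that, for all small
$s>0$, almost every $\psi$ and every measurable $F\ge0$,
\[
\int_{\mathcal U_0}F(T(K)\psi)\,\dd t\le\frac{C_1}{s}\int_{\Sigma_s}F(T(K)\psi)\,\dd t .
\]
\end{lemma}

\begin{proof}
Let $C$ be the bound of Lemma~\ref{lem:move}(b) on $\mathcal U$. Choose $r_0>0$ so that $Cr_0$ is
smaller than $c_0/2$ and than half the radius of $\mathcal U$. Let $\mathcal U_0$ be a concentric
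ball of at most half the radius, on which $|\Gamma-\Gamma_*|\le c_0r_0/4$. Started in
$\mathcal U_0\cap\{N_P>0\}$, the flow $\Phi^r_P$ of $X_P$ exists for $|r|\le r_0$ and stays in
$\mathcal U\cap\{N_P>0\}$. It is injective, with Jacobian at least $e^{-Cr_0}$, and it preserves
$f=F(T(K)\psi)$.

Fix $\psi$ such that the wave is generic for almost every $t$. For such a $t\in\mathcal U_0$,
choose $P$ as in Lemma~\ref{lem:trans}. Along the trajectory, $X_P\Gamma$ keeps its sign, and its
modulus lies between $c_0/2$ and $C$. The trajectory therefore meets $\{\Gamma=\Gamma_*\}$ at a
time $|r|\le r_0/2$. If $s<Cr_0/2$, it spends time at least $s/C$ in $\Sigma_s$. Hence
\[
\frac sC\,f(t)\le\sum_P\int_{-r_0}^{r_0}(f\ind_{\Sigma_s})(\Phi^r_P(t))\,\dd r .
\]
Integrate over $\mathcal U_0$ and change variables in each term.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:signed}]
For spin configurations $\sigma,\sigma'$ on the ladder, put
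\[
b_{\sigma,\sigma'}(K)=\frac1{|\det(I-U_\Lad)|}\prod_{e\in\Lad}
\frac{e^{K_e(\sigma_e+\sigma'_e)}}{\cosh2K_e}.
\]
These are finitely many positive continuous functions. Let $C_2\ge1$ bound the ratio of the
supremum to the infimum of each of them on $\mathcal U$. Define
\[
q_+\,\dd K=\frac{2C_1C_2}{As}\,\ind_{\Sigma_s}\,\dd t,\qquad
q_-\,\dd K=\frac1A\,\ind_{\mathcal U_0}\,\dd t,
\]
where $A$ is chosen so that $\int q\,\dd K=1$. Lemma~\ref{lem:slab} with $F=1$ shows that $A>0$.
This gives (i). After multiplication by $A$, the left side of (ii) is $O(s)$. The right side is
then a constant, which is positive because the gradient of $\Gamma$ does not vanish on
$\mathcal U$. We fix $s$ so small that (ii) holds. By Lemma~\ref{lem:slab} and the choice of
$C_2$,
\begin{equation}\label{eq:local}
\int b_{\sigma,\sigma'}(K)\,F(T(K)\psi)\,q(K)\,\dd K\ge0
\end{equation}
for almost every $\psi$ and every bounded measurable $F\ge0$.

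To prove (iii), add edges of coupling zero, so that the graph is a box with the ladders far from
its boundary. This multiplies $\pi_K(\sigma)$ by a constant. Taking the Schur complement over the
internal links of the ladders gives
\[
\det(I-U)=\det(I-\tilde U)\prod_i\det(I-U_{\Lad_i}),
\]
where $\tilde U$ is indexed by the remaining links. The rows of $\tilde U$ for the links leaving
$\Lad_i$ apply $T(K_{\Lad_i})$ to the values on the links entering $\Lad_i$. Its other rows do not
depend on the ladder couplings. By Proposition~\ref{prop:det}, $I-\tilde U$ is invertible, and so
\[
|\det(I-\tilde U)|^{-1}=\int e^{-\pi|\chi-\tilde U\chi|^2}\,\dd\chi ,
\]
the integral being over real functions $\chi$ on the remaining links. Now write $1/Z=Z/Z^2$.
Expand the numerator as a sum over $\sigma'$, and use Proposition~\ref{prop:det} in the
denominator. We obtain
\begin{equation}\label{eq:boson}
\pi_K(\sigma)=\sum_{\sigma'}\int\Omega(\sigma,\sigma',\chi)\prod_{i=1}^n
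b_{\sigma,\sigma'}(K_{\Lad_i})\,
e^{-\pi|\chi_i^{\rm out}-T(K_{\Lad_i})\chi_i^{\rm in}|^2}\,\dd\chi .
\end{equation}
Here $\chi_i^{\rm in}$ and $\chi_i^{\rm out}$ are the values on the links entering and leaving
$\Lad_i$, and $\Omega\ge0$ does not depend on the ladder couplings. Integrate \eqref{eq:boson}
against $\prod_iq(K_{\Lad_i})$. Fubini's theorem applies, because the integrand
in~\eqref{eq:boson} is nonnegative and $\pi_K\le1$. For every $\sigma'$ and almost every $\chi$,
the integral over the couplings is a product of $n$ factors of the form~\eqref{eq:local}. This
proves (iii).
\end{proof}

\section{Producing the Gibbs sample from noisier observations}\label{sec:channel}

\subsection{Channels on a cell}

Let $\Xi$ be the set of spin configurations on $\partial\Cell$ modulo the global flip. A
\emph{channel} is a family of positive probability densities $y\mapsto p_y(\xi)$, $\xi\in\Xi$, on
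some output space. The \emph{Gaussian channel} $p^\mu$ is the law of $(\tilde J_e)_{e\in\Cell}$
given $\tau_{\partial\Cell}=\xi$. Thus
\begin{equation}\label{eq:gauss}
p^\mu_y(\xi)=\prod_{e\in\Cell}\frac{e^{-(y_e^2+\mu^2)/2}\cosh\mu y_e}{\sqrt{2\pi}}\cdot
\operatorname{Av}\prod_{e\in\Cell}\bigl(1+\tau_e\tanh\mu y_e\bigr),
\end{equation}
where $\operatorname{Av}$ is the uniform average over the interior spins, with $\tau=\xi$ on the
boundary.

For a probability measure $Q$ on $\Xi$ and a signed measure $D$ on $\Xi$ of total mass zero, put
\[
I_p(Q,D)=\int\frac{D(p_y)^2}{Q(p_y)}\,\dd y .
\]
Here $Q(w)$ and $D(w)$ denote the integrals of a function $w$ on $\Xi$. Write $p\preceq p'$ if
$I_p(Q,D)\le I_{p'}(Q,D)$ for all $Q$ and $D$. By homogeneity, it suffices to check this on the
compact set $\mathcal K$ of pairs with $\sum_\xi|D(\xi)|=1$.

We use the following setting. Let $G$ be a finite subgraph of $\Z^2$, let $\mathcal C$ be a family
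of cells contained in $G$, and let $V^\circ$ be the set of vertices of $G$ that are interior to
none of them. Given $\tau$, the observation $Y^p$ consists of independent outputs of the channel
$p$ for the cells of $\mathcal C$, together with $\tilde J_e$ for the remaining edges of $G$. The
next lemma is the usual tensorization of the less-noisy order; compare~\cite{PW}.

\begin{lemma}[Comparison]\label{lem:tensor}
Let $p\preceq p'$, let $X$ be a function of $\tau_{V^\circ}$, and let $V'\subset V^\circ$. Then
\[
\E\bigl[\E[X\mid Y^p,\tau_{V'}]^2\bigr]\le\E\bigl[\E[X\mid Y^{p'},\tau_{V'}]^2\bigr].
\]
\end{lemma}

\begin{proof}
Replace $p$ by $p'$ in one cell at a time. Let $\mathcal F$ be generated by $\tau_{V'}$ and the
observations outside that cell. Let $Q$ be the conditional law of its boundary configuration
given $\mathcal F$, and put $D(\xi)=\operatorname{Cov}(X,\ind_\xi\mid\mathcal F)$. By Bayes'
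formula, observing the output $y$ changes the conditional mean of $X$ by $D(p_y)/Q(p_y)$. The mean
square of the new conditional mean is therefore $\E[\E[X\mid\mathcal F]^2]+\E I_p(Q,D)$. The pair
$(Q,D)$ does not depend on the channel used in this cell.
\end{proof}

\begin{proposition}[Exact simulation]\label{prop:sim}
Let $\mu_0,\beta_0>0$ be distinct. There is $\delta>0$ with the following property. Whenever
$|\mu-\mu_0|$, $|\mu'-\mu_0|$ and $|\beta-\beta_0|$ are at most $\delta$, there is a channel
$\hat p$ such that:
\begin{enumerate}
\item[\textup{(a)}] $\hat p\preceq p^{\mu'}$;
\item[\textup{(b)}] for all $G$ and $\mathcal C$ there is a random configuration $\hat\sigma$,
conditionally independent of $\tau$ given $Y^{\hat p}$, such that
$(\hat\sigma_x\tau_x)_{x\in V^\circ}$ has the law of $(\sigma_x)_{x\in V^\circ}$ under
$\E_\mu\gibbs{\cdot}_{G,\beta}$.
\end{enumerate}
\end{proposition}

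Note that $\mu'$ may be smaller than $\mu$. For the proof, let $q$, $\Gamma$ and $\Gamma_*$ be as
in Theorem~\ref{thm:signed}, with $\lambda=\mu_0/\beta_0$.

\subsection{Wiring a ladder to the boundary}

One ladder will lose information about one product of spins. To lose information in every
direction $D$, we use a separate wiring for each nonempty set $S\subset\partial\Cell$ of even size.

Choose $x^S\in S$. Inside $\Cell$, choose a copy $\Lad_S$ of the ladder, a path from its end $v_+$
to $x^S$, and a tree that contains $v_-$ and $S\setminus\{x^S\}$. We require the path and the tree
to be vertex-disjoint, to meet $\Lad_S$ only at $v_+$ and $v_-$ respectively, and to meet
$\partial\Cell$ only in $S$.

To see that this is possible, assume by symmetry that $x^S=(x_1,x_2)$ with $x_1\ge x_2\ge0$. Take
the square $(0,x_2)+[-10,10]^2$, and place the ladder in it with $v_-=(-5,x_2-5)$ and
$v_+=(6,x_2+6)$. The path runs right from $v_+$ to the side of the square, down to height $x_2$,
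and right to $x^S$. After the square and the path are deleted, the interior of $\Cell$ is still
connected, and it is adjacent to every boundary vertex other than $x^S$. The horizontal segment
going left from $v_-$ reaches this connected set, so the tree exists.

Let $F_S$ be the set of edges of the path and the tree, and define
\[
W^0_S(\xi)=\operatorname{Av}\prod_{e\in F_S}(1+\tau_e\tanh\mu_0),\qquad
W^1_S(\xi)=\operatorname{Av}\,\tau_{v_-}\tau_{v_+}\prod_{e\in F_S}(1+\tau_e\tanh\mu_0).
\]
Then $W_S^0>0$ and $|W^1_S|\le W^0_S$. Suppose that $y=K/\beta_0$ on $\Lad_S$, that $y=1$ on $F_S$,
and that $y=0$ on all other edges. Summing out the ladder spins other than $v_\pm$
in~\eqref{eq:gauss} shows that, as a function of $\xi$,
\begin{equation}\label{eq:wired}
p^{\mu_0}_y\ \text{ is proportional to }\ W^0_S+\Gamma(K)\,W^1_S .
\end{equation}

\begin{lemma}\label{lem:span}
For every $(Q,D)\in\mathcal K$ there is an $S$ such that
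\[
\Delta_S:=D(W^1_S)\,Q(W^0_S)-D(W^0_S)\,Q(W^1_S)\ne0 .
\]
\end{lemma}

\begin{proof}
The monomials $\xi_S$ with $|S|$ even span the functions on $\Xi$. Choose $S$ minimal under
inclusion with $D(\xi_S)\ne0$. It is nonempty, because $D$ has mass zero. Both $W^0_S$ and $W^1_S$
are combinations of the $\xi_{S'}$ with $S'\subset S$ even. The function $W^0_S$ does not depend on
the spin at $x^S$, so $D(W^0_S)=0$. The coefficient of $\xi_S$ in $W^1_S$ is positive, since $F_S$
has a subset whose vertices of odd degree are exactly $S\cup\{v_-,v_+\}$. So $D(W^1_S)\ne0$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:sim}}

\emph{The channel.} Put $w_S=W^0_S+\Gamma_*W^1_S>0$. For $\eta>0$, define signed densities of total
mass one on $\R^{E(\Cell)}$ by
\[
q_S(y)=\beta^{66}\,q(\beta y_{\Lad_S})\prod_{e\in\Cell\setminus\Lad_S}
\frac{\ind\{|y_e-\ind_{F_S}(e)|\le\eta\}}{2\eta}.
\]
The output of $\hat p$ is either a vector $y\in\R^{E(\Cell)}$ or one of the symbols $S$. Its density
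at $y$ and its mass at $S$ are
\begin{equation}\label{eq:phat}
\hat p_y(\xi)=p^\mu_y(\xi)-\kappa\sum_Sw_S(\xi)\,q_S(y),\qquad
\hat p_S(\xi)=\kappa\,w_S(\xi).
\end{equation}
The total mass is one. The $q_S$ are bounded and compactly supported, so $\hat p$ is positive for
small $\kappa>0$, uniformly for $(\mu,\beta)$ near $(\mu_0,\beta_0)$. We fix $\eta$, then $\kappa$,
then $\delta$.

\emph{Part (a).} First let $(\mu,\beta)=(\mu_0,\beta_0)$. For a positive function $w$ on $\Xi$,
write $R(w)=D(w)/Q(w)$. The symbol $S$ contributes $\kappa Q(w_S)R(w_S)^2$ to $I_{\hat p}$. The
$\kappa$-derivative at zero of the integrand at $y$ is
\[
\sum_SQ(w_S)\bigl(R(p^{\mu_0}_y)^2-2R(p^{\mu_0}_y)R(w_S)\bigr)q_S(y).
\]
Since $\int q_S=1$, these terms combine into a square. For fixed $\eta$, uniformly on $\mathcal K$,
\begin{equation}\label{eq:variation}
I_{\hat p}=I_{p^{\mu_0}}+\kappa\sum_SQ(w_S)\int\bigl(R(p^{\mu_0}_y)-R(w_S)\bigr)^2q_S(y)\,\dd y
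+O(\kappa^2).
\end{equation}
Let $\eta\to0$. By~\eqref{eq:wired}, the coefficient of $\kappa$ converges uniformly on
$\mathcal K$ to
\begin{equation}\label{eq:limit}
\sum_S\frac{\Delta_S^2}{Q(w_S)}\int\frac{(\Gamma-\Gamma_*)^2}{Q(W^0_S+\Gamma W^1_S)^2}\,q\,\dd K .
\end{equation}
On the supports of $q_\pm$, the denominator in the integral lies between $\frac14Q(W^0_S)^2$ and
$\frac94Q(W^0_S)^2$. So every integral in~\eqref{eq:limit} is negative, by
Theorem~\ref{thm:signed}(ii). By Lemma~\ref{lem:span}, the continuous function~\eqref{eq:limit} is
negative on all of $\mathcal K$. We can therefore fix $\eta$, and then $\kappa$, so that
$I_{\hat p}\le I_{p^{\mu_0}}-c$ on $\mathcal K$ for some $c>0$.

Both $I_{\hat p}$ and $I_{p^{\mu'}}$ are jointly continuous in the parameters and in
$(Q,D)\in\mathcal K$. Indeed, for the Gaussian channel the integrand is continuous and at most
$Ce^{C|y|-|y|^2/2}$. The modification in~\eqref{eq:phat} lives on a compact set, where the
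denominators are bounded below, and it is uniformly bounded and $L^1$-continuous in $\beta$. Hence
$\hat p\preceq p^{\mu'}$ once $\delta$ is small.

\emph{Part (b).} Given $Y=Y^{\hat p}$, define
\[
\hat\pi_Y(\sigma)=\int\pi_{\beta y}(\sigma)\prod_{\Cell'}q_{S(\Cell')}(y_{\Cell'})\,\dd y_{\Cell'} .
\]
The product is over the cells $\Cell'$ whose output is a symbol $S(\Cell')$. On all other edges,
$y_e$ is the observed value. The ladders in different cells are vertex-disjoint, so
$\hat\pi_Y(\sigma)\ge0$ by Theorem~\ref{thm:signed}(iii). Also $\sum_\sigma\hat\pi_Y(\sigma)=1$.
Draw $\hat\sigma$ from this probability measure.

By~\eqref{eq:phat}, $\hat p_y(\xi)+\sum_S\hat p_S(\xi)q_S(y)=p^\mu_y(\xi)$. Applying this identity
in each cell gives
\[
\E[\hat\pi_Y(\sigma)\mid\tau_{V^\circ}]=\E[\pi_{\beta\tilde J}(\sigma)\mid\tau_{V^\circ}] .
\]
So $(\hat\sigma,\tau_{V^\circ})$ has the same law as $(\sigma,\tau_{V^\circ})$ with $\sigma$ drawn
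from $\pi_{\beta\tilde J}$. Part (b) now follows from Section~\ref{sec:planted}.\qed

\section{Proofs of the main theorems}\label{sec:proofs}

Fix $\mu_0$ and a compact set $\mathcal B\subset(0,\infty)\setminus\{\mu_0\}$. By
Proposition~\ref{prop:sim} and compactness, there is one $\delta\in(0,\mu_0)$ for which the channel
$\hat p$ exists whenever $\beta\in\mathcal B$, $|\mu-\mu_0|\le\delta$ and $\mu'=\mu_0-\delta$. Write
$Y=Y^{\hat p}$.

\begin{proof}[Proof of Theorem~\ref{thm:strict}]
Let $\mathcal C$ consist of all the cells of $G$. By Proposition~\ref{prop:sim}(b),
\[
\E_\mu\gibbs{\sigma_A}_{G,\beta}=\E[\hat\sigma_A\tau_A]=\E\bigl[\hat\sigma_A\,\E[\tau_A\mid Y]\bigr].
\]
The square of the right side is at most $\E[\E[\tau_A\mid Y]^2]$. By Lemma~\ref{lem:tensor}
and~\eqref{eq:square}, this is at most $\E_{\mu'}\gibbs{\sigma_A}_{G,\mu'}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
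Take $\mu_0=\mu_*$, so that $m(\mu')=0$. Fix $\eps>0$.

\emph{Step 1: the skeleton, with free boundary conditions.} For odd $n$, dilate the tiling by cells
by the factor $n$. Each tile of the new tiling, called a \emph{block}, is a union of $n^2$ cells.
Let $G$ be the box $\Lambda_L$. Consider only the blocks contained in $G$, and let $\mathcal C$
consist of their cells. Let $\Blk^\circ$ be the interior of a block $\Blk$, and let $\mathcal F$ be
generated by $Y$ and the spins $\tau_x$ outside all these interiors. For
$x\in\Sk\cap\Blk^\circ$, put $\hat\tau_x=\E[\tau_x\mid\mathcal F]$.

Given $\mathcal F$ and $\hat\sigma$, the families $(\tau_x)_{x\in\Sk\cap\Blk^\circ}$ for different
blocks are independent, with means $\hat\tau_x$. Moreover $\hat\tau_x$ depends only on
$\tau_{\partial\Blk}$ and on the outputs in $\Blk$. By Lemma~\ref{lem:tensor}
and~\eqref{eq:square},
\[
\E\hat\tau_x^2\le\E_{\mu'}\gibbs{\sigma_x}^+_{\Blk^\circ,\mu'} .
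\]
The right side tends to $m(\mu')=0$ as the distance from $x$ to $\partial\Blk$ grows. So we can fix
$n$ such that
\[
|\partial\Blk|\le\eps|\Blk^\circ|,\qquad
\E\sum_{x\in\Sk\cap\Blk^\circ}|\hat\tau_x|\le\eps|\Blk^\circ| .
\]
At most $\eps|\Lambda_L|+O(L)$ vertices of the box lie in no $\Blk^\circ$. Therefore
\[
\Bigl|\sum_{x\in\Sk\cap\Lambda_L}\hat\sigma_x\tau_x\Bigr|\le\eps|\Lambda_L|+O(L)
+\sum_\Blk\sum_{x\in\Sk\cap\Blk^\circ}|\hat\tau_x|
+\Bigl|\sum_\Blk\sum_{x\in\Sk\cap\Blk^\circ}\hat\sigma_x(\tau_x-\hat\tau_x)\Bigr| .
\]
The blocks split into four classes of vertex-disjoint blocks. Within a class, the contributions
to the first double sum are bounded and independent. In the second double sum, the contributions
of the blocks are bounded, and they are centred and independent given $(\mathcal F,\hat\sigma)$.
Hoeffding's inequality and Proposition~\ref{prop:sim}(b) give $c>0$ such that, for large $L$,
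\[
\E_\mu\Bigl\langle\ind\Bigl\{\Bigl|\sum_{x\in\Sk\cap\Lambda_L}\sigma_x\Bigr|>5\eps|\Lambda_L|\Bigr\}
\Bigr\rangle_{G,\beta}\le e^{-cL^2}.
\]

\emph{Step 2: all spins.} Step~1 applies equally to each of the finitely many translates of the
tiling. The translated skeletons cover every vertex the same positive number of times. Since
$\eps$ was arbitrary, a union bound proves the estimate of the theorem for free boundary
conditions.

\emph{Step 3: other boundary conditions.} A fixed or periodic boundary condition multiplies Gibbs
probabilities by at most $e^{2\beta H}$, where $H$ is the sum of $|J_e|$ over the $O(L)$ added
edges. If $c$ is the constant for free boundary conditions, then
\[
\E_\mu\max_\zeta\gibbs{\ind\{|M_L|>\eps\}}^\zeta_{\Lambda_L,\beta}
\le e^{-cL^2/2}+\Pp\bigl(2\beta H>cL^2/2\bigr)\le e^{-cL^2/2+O(L)},
\]
because $\E e^{2\beta H}=e^{O(L)}$. The periodic case is identical. It follows that, almost surely,
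these maxima are summable in $L$ for every rational $\eps>0$. By the Dobrushin--Lanford--Ruelle
equations, they bound the probability of $\{|M_L|>\eps\}$ in every Gibbs state. The Borel--Cantelli
lemma completes the proof.
\end{proof}

\section{Discussion}\label{sec:discussion}

\paragraph{Other coupling laws.} Let $P_0$ be an even probability measure that has all exponential
moments and dominates a positive multiple of Lebesgue measure near $0$. Give the couplings the law
$P_\mu(\dd J)\propto e^{\mu J}P_0(\dd J)$, whose Nishimori line is again $\beta=\mu$. Both theorems
hold for this family, with three changes in the proofs.
\begin{itemize}
\item The densities in Section~\ref{sec:channel} are taken with respect to products of $P_0$.
\item The number $k$ in Lemma~\ref{lem:trans} and the value of $y$ on $F_S$ are taken small. The
$q_S$ then have bounded densities with respect to that product.
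\item For the monotonicity of $m$, note that $\mu|J|$ is stochastically increasing in $\mu$. An
observation at a smaller bias can thus be produced by lowering this quantity in a monotone
coupling and flipping the observed sign with the appropriate probability.
\end{itemize}
For example, $P_0$ may be the $\pm1$ law mixed with an arbitrarily small amount of a Gaussian law,
or convolved with an arbitrarily narrow one.

\paragraph{The role of planarity.} The boundary of the Sherrington--Kirkpatrick model is
vertical~\cite{Pei}, so gauge symmetry alone cannot give a strict improvement
of~\eqref{eq:gauge}. Our additional input is formula~\eqref{eq:boson}. It splits the global
normalization $1/Z$ into positive local factors, so that one local inequality controls any number
of ladders at once.

\paragraph{Open problems.}
\begin{itemize}
\item \emph{The $\pm J$ model.} Plaquette moves change the couplings continuously, so they are not
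available for a two-point law.
\item \emph{The cold phase.} Show that the Gibbs state in Theorem~\ref{thm:main}(b) is unique, and
that one $\delta$ works for all sufficiently low temperatures.
\item \emph{The size of the bend.} Find the order in $|\beta-\mu_*|$ of the distance between the
boundary and the line $\mu=\mu_*$. Lemma~\ref{lem:trans} is proved by compactness and gives no
rate.
\item \emph{Higher dimensions.} Find a substitute for Theorem~\ref{thm:signed} on $\Z^d$, $d\ge3$,
where Proposition~\ref{prop:det} is not available.
\end{itemize}

\end{document}
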